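\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\hh}{h}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\mo}{\mathfrak{o}}
\newcommand{\oh}{\widehat{\mathfrak{o}}}
\newcommand{\mq}{\mathfrak{q}}
\newcommand{\mc}{\mathfrak{c}}
\newcommand{\me}{\mathfrak{e}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\mpr}{\mathfrak{p}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
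\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Large values of twisted $L$-functions]{Large values and moments of twisted $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a cuspidal representation $\pi$ of $\GL_2$ over a totally real field, and let $\chi$ run through the Hecke characters of conductor $\mq$ and bounded infinity type. Put $Q=\N\mq$. For cube-free $\mq$ we prove $\sum_\chi|L(1/2,\pi\otimes\chi)|^4\ll Q^{3/2+\eps}$, so the Burgess bound holds for the $\ell^4$-norm of the whole family. For prime $\mq$ we bound the sixth and eighth moments by $Q^{13/6+\eps}$ and $Q^{23/8+\eps}$, so the $\ell^6$- and $\ell^8$-norms lie below the Burgess bound. For every $\mq$ the Weyl bound has $O(Q^{1/6+\eps})$ exceptions. The method covers Eisenstein series, and bounds the sixth moment of Dirichlet $L$-functions to a single cube-free modulus $q$ by $q^{5/4+\eps}$.
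\end{abstract}

\setcounter{tocdepth}{2}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a totally real field with ring of integers $\mo$, let $\pi$ be a unitary cuspidal representation of $\GL_2$ over $K$, and let $\chi$ be a unitary Hecke character whose conductor $\mq$ has norm $Q$. By means of shifted convolution sums, Blomer and Harcos \cite[Theorem~1]{BH2} proved
\begin{equation}\label{burgess}
L(1/2,\pi\otimes\chi)\ll_{\pi,\chi_\infty,K,\eps}Q^{\frac38+\frac\theta4+\eps},
\end{equation}
where $\theta$ is an exponent towards the Ramanujan--Petersson conjecture. Wu \cite{Wu} and Maga \cite{Ma} extended this to all number fields. Yang \cite{Ya} removed $\theta$ and so reached the Burgess exponent $3/8$, which was known over $\QQ$ from \cite{By,BH1}. These estimates concern one character at a time. Our aim is to show that the same bound, and for prime $\mq$ a smaller one, holds for a power sum over all characters of conductor $\mq$.

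To describe the family, fix a compact set $\Omega$ of unitary characters of $K_\infty^\times$. For a primitive character $\xi$ of $(\mo/\mq)^\times$ put
\[
\LL(\xi):=\sup\bigl\{|L(1/2,\pi\otimes\chi)| : \chi|_{\oh^\times}=\xi,\ \chi_\infty\in\Omega\bigr\},
\]
with $\sup\emptyset=0$. If $\Omega$ is large enough, every $\xi$ comes from some such $\chi$. Over $\QQ$ one may think of $\LL(\xi)$ as $\max_{|t|\leq 1}|L(1/2+it,\pi\otimes\xi)|$. Besides cuspidal $\pi$ we allow $\pi=1\boxplus 1$, for which $L(s,\pi\otimes\chi)=L(s,\chi)^2$. Sums over $\xi$ run through the primitive characters modulo $\mq$, and implied constants depend on $K$, $\pi$, $\Omega$, $\eps$. Let $\mq_3$ be the product of the prime powers $\mpr^\alpha\,\|\,\mq$ with $\alpha\geq3$, and put $Q_3:=\N\mq_3$.

\begin{theorem}\label{thm1}
For every $\mq$ and every $\eps>0$,
\[
\sum_\xi\LL(\xi)^4\ll Q^{\frac32+\eps}Q_3^{\frac18}
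\qquad\text{and}\qquad
\sum_{\xi:\ \LL(\xi)\geq Q^{5/16+\eps}}\LL(\xi)^4\ll Q^{\frac32+\eps}.
\]
In particular, the full fourth moment is $O(Q^{3/2+\eps})$ if $\mq$ is cube-free.
\end{theorem}

\begin{theorem}\label{thm2}
If $\mq$ is prime, then for every $\eps>0$,
\[
\sum_\xi\LL(\xi)^6\ll Q^{\frac{13}{6}+\eps}
\qquad\text{and}\qquad
\sum_\xi\LL(\xi)^8\ll Q^{\frac{23}{8}+\eps}.
\]
\end{theorem}

\begin{remark}
One term of the second sum in Theorem~\ref{thm1} gives \eqref{burgess} with $\theta=0$, for every $\mq$. One term of the eighth moment gives the exponent $3/8-1/64$ for prime $\mq$.
\end{remark}

\begin{remark}
The second moment is $O(Q^{1+\eps})$. Combining it with a pointwise bound gives the following exponents of $Q$ for prime $\mq$.
\[
\begin{array}{l|ccc}
&\text{fourth}&\text{sixth}&\text{eighth}\\ \hline
\text{from the Burgess bound}&7/4&5/2&13/4\\
\text{from the Weyl bound $\LL(\xi)\ll Q^{1/3+\eps}$}&5/3&7/3&3\\
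\text{Theorems~\ref{thm1} and \ref{thm2}}&3/2&13/6&23/8
\end{array}
\]
For general cuspidal $\pi$ the second row is conjectural. For arbitrary $\mq$ our fourth moment exponent is at most $13/8$, which is still less than $5/3$.
\end{remark}

The second moment leaves room for $Q^{1/3}$ characters that violate the Weyl bound. Theorem~\ref{thm1} replaces this number by its square root.

\begin{cor}
For every $\mq$, all but $O(Q^{1/6+\eps})$ primitive characters $\xi$ satisfy $\LL(\xi)\leq Q^{1/3}$.
\end{cor}

For $\pi=1\boxplus1$ and cube-free $\mq$ the Weyl bound is a theorem of Petrow and Young \cite{PY} over $\QQ$, and of Balkanova, Frolenkov and Wu \cite{BFW} over totally real fields. As the table shows, our results go further in this case too. We record them for $K=\QQ$. The first bound follows from the second one and the second moment of $\LL(\xi)$ by Cauchy--Schwarz.

\begin{cor}
Let $\chi$ run through the primitive Dirichlet characters to a cube-free modulus $q$. Then
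\[
\sum_\chi|L(1/2,\chi)|^6\ll q^{\frac54+\eps}\qquad\text{and}\qquad\sum_\chi|L(1/2,\chi)|^8\ll q^{\frac32+\eps}.
\]
If $q$ is prime, then also $\sum_\chi|L(1/2,\chi)|^{12}\ll q^{13/6+\eps}$.
\end{cor}

The exponents $5/4$ and $3/2$ are those which Heath-Brown's twelfth moment \cite{HB} gives for the Riemann zeta function. His argument rests on moments over short intervals. It was carried over to smooth square-free moduli by Nunes \cite{Nu}, and to powers of a fixed prime by Mili\'cevi\'c and White \cite{MW}, with divisors of the modulus supplying the short families. We know of no earlier proof of these exponents for prime moduli.

\begin{remark}
The natural goal is $\sum_\xi\LL(\xi)^6\ll Q^{2+\eps}$. This is the analogue of a theorem of Jutila \cite{Ju}, and it would give the Weyl bound for every character. We do not reach it: Theorem~\ref{thm2} is short by a factor $Q^{1/6}$. Nor have we removed the factor $Q_3^{1/8}$ from Theorem~\ref{thm1}, which comes from degenerate stationary points of character sums.
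\end{remark}

The proof starts from the family of Bykovski\u{\i} \cite{By}: we view $\pi$ as an oldform of level $\mq$ and amplify $\pi$ rather than $\chi$, as in \cite{BH1,Ya}. Fouvry, Kowalski and Michel \cite{FKM1} showed that this method uses the twisting function only through its correlations with its own fractional linear transforms. Since the amplifier does not depend on $\chi$, we can apply it to a linear combination of characters. The result is an amplified form of the Hal\'asz--Montgomery inequality \cite{Mo}, stated as Theorem~\ref{thm3} in Section~\ref{sec:large}. The periods that we use go back to Venkatesh \cite{Ve}.

For Theorem~\ref{thm2} we also need cancellation in the off-diagonal term, which is a trilinear form with a hypergeometric kernel. We obtain it by a shift by products, in the tradition of \cite{Bu,FI,KMS}, followed by a trace computation with the sums of products of \cite{Ka,FKM2}. For a recent use of such traces for Kloosterman sums see \cite{BP}. Section~\ref{part1} collects the tools, and Section~\ref{part2} contains the proofs of the theorems.

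\section{Part I: Automorphic forms and character sums}\label{part1}

\subsection{Notation}

We may assume that $Q$ is large. The letter $\eps$ denotes an arbitrarily small positive number that may change from line to line, and $A\lle B$ means $A\ll Q^\eps B$. Let $r:=[K:\QQ]$, let $\Ab=K_\infty\times\Ab_\fin$ be the adele ring, and let $\mathfrak d$ be the different. Characters modulo $\mq$ are extended by zero to $\oh=\prod_\mpr\mo_\mpr$. We fix a finite idele $q$ generating $\mq$, so $|q|=Q^{-1}$. For an idele $y$ we always write
\[
X:=\max(|y|,|y|^{-1}).
\]

An element of $K_\infty$ \emph{has size $Z$} if all its coordinates are $O(Z^{1/r})$. We use two standard counting facts, for $X\leq Q^{O(1)}$.
\begin{itemize}
\item[(C1)] Let $\mathfrak a\subseteq\mo$ be a nonzero ideal. There are $O(Z|y|/\N\mathfrak a)$ elements $b\in K^\times$ such that $b/y_\fin\in\mathfrak a\oh$ and $b/y_\infty$ has size $Z$.
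\item[(C2)] A nonzero $n\in\mo$ has $\lle1$ factorizations $n=bc$ in $K$ such that $b/y$ and $cy$ are integral at the finite places and of size $Q^{O(1)}$ at infinity.
\end{itemize}
For (C1), multiply by a unit to turn the box into a cube. For (C2), the ideal generated by $b/y_\fin$ divides $n$, and it determines $b$ up to $O((\log Q)^{r-1})$ units.

Let $G=\GL_2$, and let $B$ and $N$ be the subgroups of upper triangular and of upper unipotent matrices. Put $\ba(y)=\mat y001$, $\bn(x)=\mat1x01$ and $\bw=\mat0110$. Let $\mc$ be the conductor of $\pi$. We give $\KK:=G(\oh)$ volume one and put
\begin{align*}
\KK_1&:=\{\mat abcd\in\KK : c\equiv0,\ d\equiv1\ (\mathrm{mod}\ \mc)\},\\
\KK^*&:=\{\mat abcd\in\KK : \text{$b$ and $d$ are coprime to $\mq$}\}.
\end{align*}
If $k=\mat abcd\in\KK^*$ and $x\equiv b/d$ modulo $\mq$, then the upper right entry of $\bn(-x)k$ is divisible by $\mq$. Hence
\begin{equation}\label{iwasawa}
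k\,\ba(q)\in\bn(x)\ba(q)\KK,\qquad\text{and}\qquad k\,\ba(q)\in\bn(x)\ba(q)\KK_1\ \text{ if also $k\in\KK_1$}.
\end{equation}
We also note that
\begin{equation}\label{weyl}
\bw\,\ba(y)=y\,\ba(y^{-1})\,\bw,\qquad \bw\KK^*=\KK^*.
\end{equation}

Let $\hh$ be the function on $G(\Ab)$ which equals $|y|$ at $\bn(x)\ba(y)$ and is right invariant under the centre and the standard maximal compact subgroup. Put
\[
\Ht(g):=\max_{\gamma\in G(K)}\hh(\gamma g),\qquad
\mathcal E(g):=\sum_{\gamma\in B(K)\backslash G(K)}\hh(\gamma g)^{1+\eps}.
\]
The Eisenstein series $\mathcal E$ converges absolutely, it satisfies $\mathcal E\asymp\Ht^{1+\eps}$, and its constant term is $\ll\hh^{1+\eps}+\hh^{-\eps}$.

\subsection{Central values as periods}

Let $\varphi\in\pi$ be a pure tensor which is the newvector at every finite place and is $\mathrm O_2(K_\infty)$-finite. It is right invariant under $\KK_1$. For $\pi=1\boxplus1$ we mean by $\varphi$ the value at $s=0$ of $\zeta_K(1+2s)$ times an Eisenstein series induced from $|\cdot|^s\boxplus|\cdot|^{-s}$. Let $W=\prod_vW_v$ be the Whittaker function of $\varphi$ with respect to the standard additive character $\psi$. For each $\chi_\infty$ there is a choice of $\varphi$ such that
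\[
Z(\chi_\infty):=\int_{K_\infty^\times}W_\infty(\ba(y))\chi_\infty(y)\,d^\times y
\]
is nonzero \cite{JL}. This integral is continuous in $\chi_\infty$. After covering $\Omega$ by finitely many pieces we may therefore fix $\varphi$ with $|Z(\chi_\infty)|\gg1$ on $\Omega$.

We have $|\varphi|^2\ll\mathcal E$. If $\varphi_N$ denotes the constant term, then $\varphi-\varphi_N\ll_A\hh^{-A}$ for $\hh\geq1$. By \cite[Theorem~1]{HC} there is an $f\in C_c^\infty(G(K_\infty))$ such that
\begin{equation}\label{reproduce}
\int_{G(K_\infty)}f(g')\varphi(gg')\,dg'=\varphi(g).
\end{equation}
Our basic object is
\[
P_\xi(y):=\frac1Q\sum_{x\in\oh/\mq\oh}\xi(x)\,\varphi\bigl(\ba(y)\bn(x)\ba(q)\bigr),\qquad y\in K^\times\backslash\Ab^\times.
\]

\begin{lemma}\label{period}
For primitive $\xi$ we have
\[
\LL(\xi)\ll Q^{1/2}\int_{X\leq Q^{1+\eps}}|P_\xi(y)|\,d^\times y+Q^{-10},
\]
where the domain of integration in $K^\times\backslash\Ab^\times$ has measure $O(\log Q)$.
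\end{lemma}

\begin{proof}
At $g=\ba(y)\bn(x)\ba(q)$ we have $\hh(g)=|y|/Q$, and $\varphi_N(g)$ does not depend on $x$. If $x$ is coprime to $\mq$, then \eqref{iwasawa} and \eqref{weyl} give $\hh(\bw g)=1/(|y|Q)$. They also show that $\varphi_N(\bw g)$ does not depend on $x$, because either $\varphi_N=0$ or $\varphi$ is $\KK$-invariant. Since $\sum_x\xi(x)=0$, it follows that $P_\xi(y)\ll_A(X/Q)^{-A}$ for $X\geq Q$.

Let $\chi$ restrict to $\xi$ on $\oh^\times$. The integral of $P_\xi(y)\chi(y)|y|^s$ over $K^\times\backslash\Ab^\times$ is thus entire in $s$. For large $\Re s$ it unfolds to
\[
\int_{\Ab^\times}\Bigl(\frac1Q\sum_x\xi(x)\psi(xy)\Bigr)W(\ba(yq))\chi(y)|y|^s\,d^\times y.
\]
The newvector $W_\mpr(\ba(\cdot))$ is supported on $\mathfrak d_\mpr^{-1}$, and we normalize it to be $1$ on the generators of this ideal. At $\mpr\nmid\mq$ the local integral is then $L_\mpr(1/2+s,\pi\otimes\chi)$ times a factor of modulus one at $s=0$. At $\mpr^\alpha\,\|\,\mq$ the Gauss sum forces $yq$ to generate $\mathfrak d_\mpr^{-1}$, and the local integral has modulus $(\N\mpr)^{-\alpha/2}$ at $s=0$. The Euler factors of $L(1/2,\pi\otimes\chi)$ at $\mpr\mid\mq$ are bounded, and they equal $1$ unless $\mpr\mid\mc$. The lemma follows on putting $s=0$.
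\end{proof}

\subsection{The amplifier}

Let $L\geq Q^\eps$. Consider the prime ideals not dividing $\mq$, of norm in $[L,2L]$, that have a totally positive generator $\ell\equiv1$ modulo $\mc$. For each of them choose one such generator with all conjugates $\asymp L^{1/r}$, and let $\PP(L)$ be the set of these generators. We write $\lambda$ for the normalized Hecke eigenvalues of $\pi$.

\begin{lemma}\label{amplifier}
We have $\sum_{\ell\in\PP(L)}|\lambda(\ell)|\gg L^{1-\eps}$.
\end{lemma}

\begin{proof}
For $\pi=1\boxplus1$ this is the prime ideal theorem for ray classes. Let $\pi$ be cuspidal. Sum $-(L'/L)(s,\pi\times\tilde\pi\otimes\eta)$, without the Euler factors at $\mc$, over the narrow ray class characters $\eta$ modulo $\mc$. The resulting Dirichlet series has nonnegative coefficients and a simple pole at $s=1$. By \cite{Sh} it has no other singularity on $\Re s=1$. Higher prime powers are negligible since $\theta<1/4$, and so are the boundedly many prime divisors of $\mq$ with norm in $[L,2L]$. The Wiener--Ikehara theorem therefore gives $\sum_{\ell}|\lambda(\ell)|^2\gg L/\log L$. On the other hand, Rankin--Selberg theory for the adjoint lift \cite{GJ} gives $\sum_\ell|\lambda(\ell)|^4\ll L^{1+\eps}$. Now apply H\"older's inequality.
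\end{proof}

An \emph{amplifier of length $L$} is either the set $\PP(L)$, or the set of products $\PP(L')\PP(L'')$, where $L'L''\asymp L$ and the ranges $[L',2L']$ and $[L'',2L'']$ are disjoint. We choose $|s_\ell|=1$ with $s_\ell\lambda(\ell)=|\lambda(\ell)|$ for prime $\ell$, and we extend $s_\ell$ multiplicatively.

\subsection{A pre-trace inequality}

For a matrix $g=\mat abcd$ which is integral and invertible at the primes dividing $\mq$ we put
\[
C_{\xi,\xi'}(g):=\sum_{x\in\oh/\mq\oh}\xi(ax+b)\,\overline{\xi(cx+d)}\,\overline{\xi'(x)}.
\]
Let $\mathcal S$ be a set of $R$ primitive characters modulo $\mq$, and let $z_\xi$ be complex numbers with $\sum_{\xi\in\mathcal S}|z_\xi|^2=1$. Define a function $\Phi$ on $G(\Ab_\fin)$, supported on $\KK_1\cap\KK^*$, by
\[
\Phi\bigl(\mat abcd\bigr):=\sum_{\xi\in\mathcal S}z_\xi\,\xi(b)\overline{\xi(d)},\qquad\mat abcd\in\KK_1.
\]
The part of $\KK_1$ on which $d$ is coprime to $\mq$ has volume $V_\mq$ with $Q^{-\eps}\ll V_\mq\leq1$. It is left invariant under $\bn(\oh)$, so $b/d$ is uniformly distributed modulo $\mq$ on it. Hence $\|\Phi\|_2\leq1$, and by \eqref{iwasawa},
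\begin{equation}\label{Phi}
\int\Phi(k)\,\varphi(\ba(y)k\,\ba(q))\,dk=V_\mq\sum_{\xi\in\mathcal S}z_\xi P_\xi(y).
\end{equation}
Let $\CC(g):=\int\Phi(gk)\overline{\Phi(k)}\,dk$, where only the components at the primes dividing $\mq\mc$ are taken into account. This vanishes unless $g$ lies in $\KK_1$ at those primes, and in that case
\begin{equation}\label{gram}
\CC(g)=\frac{V_\mq}{Q}\sum_{\xi,\xi'\in\mathcal S}z_\xi\overline{z_{\xi'}}\,C_{\xi,\xi'}(g).
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{trivial}
|\CC(g)|\leq1,\qquad\sum_{\xi,\xi'\in\mathcal S}|z_\xi z_{\xi'}|\leq R.
\end{equation}

For $\gamma=\mat abcd\in G(K)$ put $\gamma^y:=\ba(y)^{-1}\gamma\,\ba(y)=\mat a{b/y}{cy}d$. Let $\MM(L)$ be the set of $\gamma\in G(K)$ with determinant coprime to $\mq$ such that the entries of $\gamma^y$ are integral at the finite places and have size $L$ at infinity. The constant implicit in the word ``size'' is taken large in terms of the support of the fixed function
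\[
\kappa(g):=\int_{G(K_\infty)} f(gg')\overline{f(g')}\,dg'.
\]

\begin{lemma}\label{pretrace}
Let $X\leq Q^{1+\eps}$ and $P:=\sum_{\xi\in\mathcal S}z_\xi P_\xi(y)$. Then
\begin{equation}\label{cusp}
|P|^2\lle\frac1X\sum_\gamma|\CC(\gamma^y)|,
\end{equation}
where $\gamma$ runs through the upper and the lower unipotent matrices in $\MM(1)$. For an amplifier $\mathcal A$ of length $L\leq Q$ we have
\begin{equation}\label{amplified}
|P|^2\lle\frac1{L^3}\sum_{\ell_1,\ell_2\in\mathcal A}s_{\ell_1}\overline{s_{\ell_2}}\sum_{t\mid\ell_1,\ell_2}\N t
\sum_{\substack{\gamma\in\MM(L/\N t)\\ \det\gamma\in\ell_1\ell_2t^{-2}\mo^\times}}\kappa\Bigl(\frac{t\gamma^y_\infty}{\ell_2}\Bigr)\CC(\gamma^y),
\end{equation}
where $t$ runs through the square-free products of the chosen prime generators common to $\ell_1$ and $\ell_2$, including $t=1$.
\end{lemma}

\begin{proof}
Let $F$ be a compactly supported function on $G(\Ab)$ and $\Gamma$ a subgroup of $G(K)$. Folding and Cauchy--Schwarz give
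\begin{equation}\label{CS}
\Bigl|\int_{G(\Ab)}F(g)\varphi(\ba(y)g\,\ba(q))\,dg\Bigr|^2\ll I\sum_{\gamma\in\Gamma}\int_{G(\Ab)}F(\gamma^yg)\overline{F(g)}\,dg,
\end{equation}
where $I$ is the integral of $\mathcal E(g\,\ba(q))$ over the image of $\ba(y)\operatorname{supp}F$ in $\Gamma\backslash G(\Ab)$.

First take $F=f\otimes\Phi$. By \eqref{reproduce} and \eqref{Phi} the left side of \eqref{CS} is $V_\mq^2|P|^2$. If $|y|\geq1$, choose $\Gamma=N(K)$, and enlarge the domain of $I$ to $N(K)\backslash N(\Ab)\ba(y)\operatorname{supp}F$. This set has volume $O(1/X)$ by the Iwasawa decomposition, and on it $\hh(g\,\ba(q))\asymp X/Q$ by \eqref{iwasawa}. We may replace $\mathcal E$ by its constant term, so $I\lle1/X$. If $|y|<1$, choose $\Gamma=\bw N(K)\bw$. Left multiplication by $\bw$ and \eqref{weyl} then give the same bound for $I$. This proves \eqref{cusp}.

Next let $M(\mpr^i)$ be the set of matrices over $\mo_\mpr$ whose determinant has valuation $i$. Obtain $\Phi_\ell$ from $\Phi$ by replacing its factor at each $\mpr\mid\ell$ with the indicator function of $M(\mpr)$. Take $F=\sum_{\ell\in\mathcal A}s_\ell\,f\otimes\Phi_\ell$ and $\Gamma=G(K)$. By Lemma~\ref{amplifier} the left side of \eqref{CS} is
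\[
V_\mq^2\Bigl(\sum_{\ell\in\mathcal A}|\lambda(\ell)|\sqrt{\N\ell}\Bigr)^2|P|^2\gg Q^{-\eps}L^3|P|^2.
\]
On the domain of $I$ the quantity $|\det g|$ varies by a bounded factor, and $\Ht(g\,\ba(q))\ll XLQ$. Integration over a Siegel set gives $I\lle1$.

It remains to evaluate $\int\Phi_{\ell_1}(gg')\overline{\Phi_{\ell_2}(g')}\,dg'$. The primes dividing $\mq\mc$ contribute $\CC(g)$. At another prime $\mpr$, with uniformizer $\varpi$, the local factor is
\[
\mathbf 1_{G(\mo_\mpr)}(g),\qquad \mathbf 1_{M(\mpr)}(g),\qquad \mathbf 1_{M(\mpr)}(\varpi g),\qquad \mathbf 1_{M(\mpr^2)}(\varpi g)+\N\mpr\cdot\mathbf 1_{G(\mo_\mpr)}(g),
\]
according as $\mpr$ divides neither $\ell_i$, only $\ell_1$, only $\ell_2$, or both. The last formula is the Hecke relation. We multiply out and replace $\gamma$ by $t\gamma/\ell_2$. This does not change $\CC$, since $t/\ell_2$ is coprime to $\mq$ and congruent to $1$ modulo $\mc$. We arrive at \eqref{amplified}.
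\end{proof}

\subsection{Correlations of two characters}

Let $\mq_0$ be the ideal of largest norm whose square divides $\mq_3$.

\begin{lemma}\label{local}
For primitive $\xi,\xi'$ there are $\tau,\tau'\in\oh^\times$ with the following property. For $g=\mat abcd$ put $\mg_1:=\gcd(a,d,\mq)$, $\mg_2:=\gcd(b,c,\mq)$ and $D:=(\tau-\tau')^2ad-(\tau+\tau')^2bc$. Then
\[
C_{\xi,\xi'}(g)\lle Q^{1/2}\,\N(\mg_1\mg_2)\,\bigl(\N\gcd(D,\mq_0)\bigr)^{1/2}.
\]
The last factor can be omitted if one entry of $g$ is zero.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem it suffices to treat $\mq=\mpr^\alpha$, with a constant depending only on $K$. Put $p=\N\mpr$ and $h=\lfloor\alpha/2\rfloor$, and let $v$ be the valuation at $\mpr$.

Let $\alpha=1$. If $\mpr\mid\mg_1\mg_2$, the bound is trivial. Otherwise $(ax+b)/(cx+d)$ has, modulo $\mpr$, a simple zero or pole different from $0$ and $\infty$, and Weil's bound applies.

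Let $\alpha\geq2$, and let $\psi_0$ be a primitive additive character of $\mo_\mpr/\mpr^\alpha$. There is a unit $\tau$ such that $\xi(1+z)=\psi_0(\tau z)$ for $v(z)\geq\alpha-h$. If $\alpha$ and $p$ are odd, we can choose it so that $\xi(1+z)=\psi_0(\tau(z-z^2/2))$ for $v(z)\geq h$, because $3h\geq\alpha$. Define $\tau'$ in the same way for $\xi'$, and put
\[
A(x):=\tau'(ax+b)(cx+d)-\tau(ad-bc)x,\qquad J(x):=\frac{-A(x)}{x(ax+b)(cx+d)}.
\]
Replacing $x$ by $x+z$ multiplies a nonzero term of $C_{\xi,\xi'}(g)$ by $\psi_0(J(x)z)$ in the first range of $z$, and by $\psi_0(J(x)z+J'(x)z^2/2)$ in the second.

Let $\varrho(\beta)$ be the number of units $x$ modulo $\mpr^\beta$ with $A(x)\equiv0$. The first expansion gives $|C_{\xi,\xi'}(g)|\leq p^{\alpha-h}\varrho(h)$, and we use this if $\alpha$ or $p$ is even. If both are odd, we use the second expansion on each root $x$ modulo $\mpr^h$. For at most two of them $A'(x)$ is a unit, and each of these gives a Gauss sum of modulus $p^{\alpha/2}$. For the others the phase is linear in $z$, and the sum over $z$ vanishes unless all lifts of $x$ are roots modulo $\mpr^{h+1}$. So in this case $|C_{\xi,\xi'}(g)|\leq2p^{\alpha/2}+p^h\varrho(h+1)$.

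It now suffices to show, for $1\leq\beta\leq\alpha$, that
\begin{equation}\label{roots}
\varrho(\beta)\leq2\,\N(\mg_1\mg_2)\,p^{\lfloor\min(v(D),\beta)/2\rfloor},
\end{equation}
without the last factor if an entry is zero. The discriminant of $A$ is $(ad-bc)D$. The content $\mpr^\mu$ of $A$ divides $ac$ and $bd$, and since $ad-bc$ is a unit this gives $p^{\min(\mu,\beta)}\leq\N(\mg_1\mg_2)$. We may therefore assume $\mu<\beta$. After dividing by the content, at the cost of a factor $p^\mu$, we have to count the roots of a primitive polynomial modulo $\mpr^{\beta'}$, where $\beta'=\beta-\mu$.

If an entry of $g$ is zero, then $A(x)$ or $A(x)/x$ has degree at most one, and there is at most one unit root. In general we expand around a root, and the congruence becomes $z(A_2z+A_1)\equiv0$, where $A_1^2$ is congruent to the discriminant. If $A_1$ is a unit, there are at most two solutions. Otherwise $A_2$ is a unit, and there are at most $2p^{\min(v(A_1),\lfloor\beta'/2\rfloor)}$ solutions. This proves \eqref{roots}.
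\end{proof}

\subsection{Character sums to prime moduli}

In this section $\mq$ is prime, $\FF:=\mo/\mq$, and $\xi,\xi'$ are nontrivial. Put
\[
H(t):=Q^{-1/2}\sum_{z\in\FF}\overline{\xi'(z)}\,\xi(1-z)\,\overline{\xi(1-tz)},\qquad t\in\FF\setminus\{0,1\},
\]
and $H(0)=H(1)=H(\infty):=0$. If all entries of $g$ are nonzero in $\FF$, the substitution $x=-bz/a$ gives
\begin{equation}\label{factor}
C_{\xi,\xi'}(g)=Q^{1/2}\,\xi(b/d)\,\overline{\xi'(-b/a)}\,H\Bigl(\frac{bc}{ad}\Bigr).
\end{equation}

\begin{lemma}\label{products}
Let $u_i\neq v_i$ be elements of $\FF$ and let $H_i\in\{H,\overline H\}$, for $1\leq i\leq k$. If the set $\{u_1,v_1\}$ differs from $\{u_i,v_i\}$ for all $i>1$, then
\[
\sum_{x\in\FF}\prod_{i=1}^kH_i\Bigl(\frac{x+v_i}{x+u_i}\Bigr)\ll_kQ^{1/2}.
\]
\end{lemma}

\begin{proof}
The function $Q^{1/2}H$ is the multiplicative convolution of $\bar\xi(1-t)$ and $(\xi'\bar\xi)(t)\,\xi(t-1)$. Up to a constant of modulus one, $H$ is therefore the normalized trace function of Katz's hypergeometric sheaf $\mathcal H$ with the characters $1,\xi'\bar\xi$ at $0$ and $\bar\xi,\xi'$ at $\infty$. These two lists are disjoint. By \cite[Theorem~8.4.2]{Ka}, $\mathcal H$ is pure, tame, geometrically irreducible, and lisse of rank two outside $\{0,1,\infty\}$. Its local monodromy at $0$ and at $\infty$ has one Jordan block for each distinct character. At $1$ it is a pseudoreflection whose determinant is the quotient of the products of the two lists. That quotient is trivial here, so the geometric monodromy group contains a nontrivial unipotent element. Being irreducible, it contains $\SL_2$. Moreover none of the three local monodromies is scalar.

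Let $\mathcal H_i$ be the pullback of $\mathcal H$, or of its dual, that corresponds to the $i$-th factor. Its projective monodromy representation has Zariski dense image in $\PGL_2$ and is ramified exactly at $-u_i$, $-v_i$ and $\infty$. So the first of these representations is not equivalent to any of the others. The group $\PGL_2$ is simple and has only inner automorphisms. By Goursat's lemma (cf.\ \cite[Section~1.8]{Ka} and \cite{FKM2}), the joint projective monodromy group thus contains $\PGL_2\times1\times\dots\times1$. Taking commutators, we see that the geometric monodromy group of $\bigoplus\mathcal H_i$ contains $\SL_2\times1\times\dots\times1$. Hence $\bigotimes\mathcal H_i$ has no geometric coinvariants. This sheaf is tame of rank $2^k$ with at most $2k+1$ singularities, and the bound follows from the trace formula and Deligne's theorem \cite{De}.
\end{proof}

We also need a bound for incomplete sums. By \cite{BFW}, a unitary Hecke character $\chi$ of $K$ with cube-free conductor satisfies $L(1/2,\chi)\ll C(\chi)^{1/6+\eps}$, where $C(\chi)$ is the analytic conductor. It follows that for nontrivial $\xi$, any idele $y$, and $f_0$ in a bounded subset of $C_c^\infty(K_\infty)$,
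\begin{equation}\label{incomplete}
\sum_{\substack{b\in K^\times\\ b/y_\fin\in\oh}}\xi(b/y_\fin)\,f_0(b/y_\infty)\lle|y|^{1/2}Q^{1/6}.
\end{equation}
Indeed, Mellin inversion on $K^\times\backslash\Ab^\times$ expresses the left side through the entire functions $L(s,\chi)$ with $\chi|_{\oh^\times}=\bar\xi$, weighted by $|y|^s$ and the Mellin transform of $f_0$. We move to the line $\Re s=1/2$, on which that transform decays rapidly in all archimedean parameters.

\section{Part II: Large values and moments}\label{part2}

\subsection{Where the exponents come from}

This section is only a guide, and nothing in it is used later. Let $K=\QQ$, let $Q$ be prime, and ignore epsilons. Suppose that $R$ characters have $\LL(\xi)\approx V$. The central value is a Dirichlet polynomial of length $Q$, and the Hal\'asz--Montgomery inequality with the P\'olya--Vinogradov bound gives $RV^2\ll Q+RQ^{1/2}$. This is no better than the second moment, but for $V>Q^{1/4}$ the second term is smaller than it needs to be. An amplifier of length $L$ trades one term against the other:
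\[
RV^2\ll Q/L+RLQ^{1/2}.
\]
With $L$ slightly below $V^2Q^{-1/2}$ we get $RV^4\ll Q^{3/2}$.

The second term comes from estimating trivially a sum of $H(n/m)$ over $m,n\ll L^2$, with weights depending on $m$, on $n$ and on $m-n$. The last weight is the square of the amplifier, so we can make it factorable. For $m-n=ew$ with $w\ll U$, we cut the sum into blocks in which $m$ and $n$ run through progressions with difference $e$ and length $U$. The matrix of such a block depends on a single parameter modulo $Q$, and about $L^4/U$ values of this parameter occur. We bound the $2j$-th moment of the operator norm over all $Q$ values. For $U^{j-1}=Q^{1/2}$ this replaces $L$ in the second term by $U^{1/2}L^{1-2/j}$. The choices $j=4$ and $j=3$ give $RV^6\ll Q^{13/6}$ and $RV^8\ll Q^{23/8}$.

\subsection{Sums over matrices}

We call a matrix \emph{monomial} if it is diagonal or antidiagonal.

\begin{lemma}\label{average}
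Let $1\ll L\ll Q$ and $X\leq Q^{1+\eps}$. Then
\[
\sum_{\gamma\in\MM(L)}|\CC(\gamma^y)|\lle L^2+RQ^{-1/2}\bigl(L^3X+L^4+L^2Q_3^{1/4}\bigr).
\]
The monomial matrices contribute $\lle L^2$, and the other matrices with a zero entry contribute $\lle RQ^{-1/2}L^3X$.
\end{lemma}

\begin{proof}
Write $\gamma=\mat abcd$, $m=ad$ and $n=bc$, so that $m,n\in\mo$ have size $L^2$. By (C2) there are $\lle L^2$ monomial matrices, and for them we use $|\CC|\leq1$. For the others, \eqref{gram} and \eqref{trivial} reduce our task to bounding $Q^{-1/2}\sum_\gamma|C_{\xi,\xi'}(\gamma^y)|$ for a fixed pair $\xi,\xi'$. We apply Lemma~\ref{local}.

If $c=0$ and $b\neq0$, there are $O(L^2)$ choices for $a$ and $d$, and $\mg_1=\mo$. By (C1) the sum of $\N\mg_2$ over $b$ is $\lle L|y|$. The case $b=0$ is the same with $|y|^{-1}$ in place of $|y|$. If $a=0$ or $d=0$, there are $\lle L^2$ choices for $b$ and $c$, and the sum of $\N\mg_1$ over the remaining nonzero entry is $\lle L$. Together these cases contribute $\lle L^3X$.

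By (C2) the matrices with $mn\neq0$ contribute
\[
\lle\sum_{\mg_1,\mg_2\mid\mq}\ \sum_{\me\mid\mq_0}\N(\mg_1\mg_2)(\N\me)^{1/2}\,\Lambda(\mg_1,\mg_2,\me).
\]
Here $\Lambda$ counts the pairs of nonzero $m,n$ of size $L^2$ in the $\mo$-module defined by
\[
m\in\mg_1^2,\qquad n\in\mg_2^2,\qquad(\tau-\tau')^2m\equiv(\tau+\tau')^2n\pmod{\me}.
\]
The two coefficients in the congruence differ by $4\tau\tau'$. So the index of this module in $\mo^2$ is $\gg\max(\N(\mg_1\mg_2)^2,\N\me)\geq\N(\mg_1\mg_2)(\N\me)^{1/2}$.

Suppose that the pairs counted span $K^2$. Multiplying two independent ones by an integral basis gives $2r$ independent lattice vectors of size $L^2$. Then the number of lattice points is at most a constant times the volume divided by the covolume, so $\Lambda\ll L^4\N(\mg_1\mg_2)^{-1}(\N\me)^{-1/2}$. If the pairs lie on a line, each of $m,n$ determines the other, and (C1) gives $\Lambda\ll L^2/\max(\N\mg_1,\N\mg_2)^2\leq L^2/\N(\mg_1\mg_2)$. As $\N\mq_0\leq Q_3^{1/2}$, the total is $\lle L^4+L^2Q_3^{1/4}$.
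\end{proof}

\subsection{A trilinear form}

\begin{lemma}\label{trilinear}
Let $\mq$ be prime, $j\in\{3,4\}$, $U:=Q^{1/(2j-2)}$ and $U^j\leq L^4\leq QU$. Let $\alpha_m$, $\beta_n$, $\sigma_e$, $\rho_w$ be bounded by $1$ and supported on nonzero elements of $\mo$ of sizes $L^2$, $L^2$, $L^2/U$, $U$, respectively. Then
\[
T:=\sum_{m-n=ew}\alpha_m\beta_n\sigma_e\rho_w\,H(n/m)\lle U^{1/2}L^{4-2/j}.
\]
\end{lemma}

\begin{proof}
Since $L^2\leq Q^{5/8}$, nonzero elements of $\mo$ of size $L^2$ are nonzero in $\FF$. Let $\mathcal U\subset\mo$ be a set of $\asymp U$ elements of size $U$, and let $\mathcal V$ be the set of $u-w$ with $u\in\mathcal U$ and $\rho_w\neq0$. Then $\#\mathcal V\ll U$. We replace $m$ by $m+eu$, put $v=u-w$, and average over $u$:
\[
T=\frac1{\#\mathcal U}\sum_e\sigma_e\sum_m\ \sum_{u\in\mathcal U}\sum_{v\in\mathcal V}\alpha_{m+eu}\,\beta_{m+ev}\,\rho_{u-v}\,H\Bigl(\frac{m+ev}{m+eu}\Bigr).
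\]
Here $m$ still has size $L^2$. For $x\in\FF$ consider the matrix
\[
M_x:=\Bigl(\rho_{u-v}\,H\Bigl(\frac{x+v}{x+u}\Bigr)\Bigr)_{u\in\mathcal U,\,v\in\mathcal V},
\]
and let $\nu(x)$ be the number of pairs $(m,e)$ in the sum with $m\equiv xe$ modulo $\mq$. Then
\[
T\ll\sum_{x\in\FF}\nu(x)\|M_x\|,
\]
where $\|\cdot\|$ is the operator norm.

Put $Z:=L^4/U\leq Q$. Clearly $\sum_x\nu(x)\ll Z$. We claim that $\sum_x\nu(x)^2\lle Z$. This sum counts solutions of $me'\equiv m'e$. Those with $m=0$ have $m'=0$, and their number is $O(L^4/U^2)$. For the others, $me'-m'e$ is an element of $\mq$ of size $Z$, which leaves $O(1)$ possibilities by (C1). Given this element and $(m',e)$, there are $\lle1$ choices for $(m,e')$ by (C2). This proves the claim.

Next we use $\|M_x\|^{2j}\leq\tr(M_xM_x^*)^j$. The trace is a sum over closed walks $u_1,v_1,\dots,u_j,v_j$ in $\mathcal U\cup\mathcal V$, with one factor $H$ or $\overline H$ for each step. Consecutive vertices are distinct because $\rho_0=0$, and distinct vertices remain distinct in $\FF$. If some unordered edge is used exactly once, the sum over $x$ is $O(Q^{1/2})$ by Lemma~\ref{products}. Any other walk has at most $j$ distinct edges, hence at most $j+1$ distinct vertices. There are $O(U^{j+1})$ such walks, and for them we use Weil's bound $H\ll1$. Therefore
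\[
\sum_{x\in\FF}\|M_x\|^{2j}\ll Q^{1/2}U^{2j}+QU^{j+1}=2U^{3j-1}.
\]
By H\"older's inequality,
\[
T\ll\Bigl(\sum_x\nu(x)\Bigr)^{1-\frac1j}\Bigl(\sum_x\nu(x)^2\Bigr)^{\frac1{2j}}\Bigl(\sum_x\|M_x\|^{2j}\Bigr)^{\frac1{2j}}
\lle Z^{1-\frac1{2j}}U^{\frac32-\frac1{2j}},
\]
and the right side equals $U^{1/2}L^{4-2/j}$.
\end{proof}

\subsection{An amplified large values inequality}\label{sec:large}

The following estimate is the core of the paper.

\begin{theorem}\label{thm3}
Let $\mathcal S$ be a set of $R$ primitive characters modulo $\mq$, and let $X\leq Q^{1+\eps}$. Then
\begin{equation}\label{LV0}
\sum_{\xi\in\mathcal S}|P_\xi(y)|^2\lle1.
\end{equation}
For $Q^\eps Q_3^{1/8}\leq L\leq Q$ we have
\begin{equation}\label{LV1}
\sum_{\xi\in\mathcal S}|P_\xi(y)|^2\lle\frac1L+\frac{RL}{Q^{1/2}}.
\end{equation}
If $\mq$ is prime and $j$, $U$, $L$ are as in Lemma~\ref{trilinear}, then
\begin{equation}\label{LV2}
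\sum_{\xi\in\mathcal S}|P_\xi(y)|^2\lle\frac1L+\frac{R\,U^{1/2}L^{1-2/j}}{Q^{1/2}}.
\end{equation}
\end{theorem}

\begin{proof}
Choose $z_\xi$ proportional to $\overline{P_\xi(y)}$, so that the left side is the quantity $|P|^2$ of Lemma~\ref{pretrace}. The sum in \eqref{cusp} has $O(X)$ terms, and \eqref{LV0} follows from \eqref{trivial}. All these terms have a zero entry, so Lemma~\ref{average} also gives
\[
|P|^2\lle X^{-1}+RQ^{-1/2}.
\]
This implies \eqref{LV1} and \eqref{LV2} if $X\geq L$. From now on let $X\leq L$.

To prove \eqref{LV1}, we apply \eqref{amplified} with $\mathcal A=\PP(L)$ and take absolute values. For $t=1$ each matrix arises from $O(1)$ pairs $\ell_1,\ell_2$. The remaining terms have $t=\ell_1=\ell_2$. Hence by Lemma~\ref{average},
\[
L^3|P|^2\lle\sum_{\gamma\in\MM(L)}|\CC(\gamma^y)|+L^2\sum_{\gamma\in\MM(1)}|\CC(\gamma^y)|\lle L^2+RQ^{-1/2}\bigl(L^4+L^2Q_3^{1/4}\bigr),
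\]
and \eqref{LV1} follows.

We turn to \eqref{LV2}. Put $Y:=U^{1/2}L^{1-2/j}$. The hypothesis on $L$ reads $Q^{3/16}\leq L\leq Q^{5/16}$ for $j=3$, and $Q^{1/6}\leq L\leq Q^{7/24}$ for $j=4$. In both cases
\begin{equation}\label{Ybig}
Y\geq\max\bigl(Q^{1/6},\,U^{1/2},\,LU^{-1/2}\bigr).
\end{equation}
We apply \eqref{amplified} with $\mathcal A=\PP(L')\PP(L'')$, where $L''=U^{1/2}$ and $L'\asymp LU^{-1/2}$ is chosen so that the two ranges are disjoint. We have to show that the multiple sum in \eqref{amplified} is
\begin{equation}\label{goal}
\lle L^2+RQ^{-1/2}L^3Y.
\end{equation}
For $\gamma\in\MM(L)$, every nonzero entry of $\gamma^y_\fin$ generates an ideal of norm $O(L^2)$, and so it is coprime to $\mq$.

\emph{Terms with $t\neq1$.} Here $L/\N t\asymp L_0$ for some $L_0\in\{1,L',L''\}$. For each $L_0$ the sum of $\N t$ over the possible $t$ is $O(L^2/L_0^2)$, and $t$ and $\gamma$ determine $\ell_1,\ell_2$ up to $O(1)$ choices. By Lemma~\ref{average} these terms contribute
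\[
\lle\frac{L^2}{L_0^2}\Bigl(L_0^2+RQ^{-1/2}\bigl(L_0^3X+L_0^4\bigr)\Bigr)\ll L^2+RQ^{-1/2}L^3L_0,
\]
which is admissible by \eqref{Ybig}.

Now let $t=1$. The monomial matrices contribute $\lle L^2$. For the others we insert \eqref{gram} and fix $\xi,\xi'$. It suffices to show that
\begin{equation}\label{pair}
Q^{-1/2}\sum_{\ell_1,\ell_2\in\mathcal A}s_{\ell_1}\overline{s_{\ell_2}}\sum_\gamma\kappa(\gamma^y_\infty/\ell_2)\,C_{\xi,\xi'}(\gamma^y)\lle L^3Y.
\end{equation}
Here $\gamma=\mat abcd\in\MM(L)$ is not monomial, $\det\gamma\in\ell_1\ell_2\mo^\times$, and $cy_\fin\equiv0$, $d\equiv1$ modulo $\mc$.

\emph{Matrices with one zero entry.} There are $\lle L^3$ matrices with $a=0$ or $d=0$, and by Lemma~\ref{local} they contribute $\lle L^3$ to \eqref{pair}. For $c=0$ we fix $\ell_1,\ell_2,a,d$ in one of $\lle L^2$ ways. Then $C_{\xi,\xi'}(\gamma^y)$ is $(\xi\overline{\xi'})(b/y_\fin)$ times a Jacobi sum, up to a factor of modulus one that does not depend on $b$. If $\xi=\xi'$, the Jacobi sum has modulus $1$, and the trivial estimate gives a contribution $\lle Q^{-1/2}L^3X\leq L^3$. If $\xi\neq\xi'$, it has modulus $Q^{1/2}$. The sum over $b$ is then $\lle(LX)^{1/2}Q^{1/6}$ by \eqref{incomplete}, and the contribution is $\lle L^3Q^{1/6}$. The case $b=0$ is treated in the same way, by summing the character $\bar\xi\xi'$ over $c$. All of this is admissible by \eqref{Ybig}.

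\emph{Matrices without zero entries.} By the support of $\kappa$, the unit $u:=\det\gamma/(\ell_1\ell_2)$ lies in a fixed finite set, and we fix it. Write $\ell_i=\ell_i'\ell_i''$ with $\ell_i'\in\PP(L')$ and $\ell_i''\in\PP(L'')$. Consider the four entries of $L^{-1/r}\gamma^y_\infty$ together with $\ell_2'/(L')^{1/r}$ and $\ell_2''/(L'')^{1/r}$. The last two lie in a fixed compact subset of $K_\infty^\times$. So the weight $\kappa(\gamma^y_\infty/\ell_2)$ is the value, at these six variables, of a function from a bounded subset of $C_c^\infty(K_\infty^6)$. Fourier inversion separates the six variables at bounded cost.

Each of the size and congruence conditions involves only one entry, and we keep them. We insert \eqref{factor} and put
\[
m=ad,\qquad n=bc,\qquad e=u\ell_1'\ell_2',\qquad w=\ell_1''\ell_2''.
\]
The determinant condition becomes $m-n=ew$. We obtain a sum as in Lemma~\ref{trilinear}, whose coefficients are $\lle1$ by (C2). It is $\lle L^3Y$. This proves \eqref{pair}, hence \eqref{goal} and \eqref{LV2}.
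\end{proof}

\subsection{Bounds for the moments}

We now deduce Theorems~\ref{thm1} and~\ref{thm2}. By Lemma~\ref{period} and Minkowski's inequality we have, for $k\geq1$,
\begin{equation}\label{minkowski}
\sum_\xi\LL(\xi)^k\lle1+Q^{k/2}\sup_{X\leq Q^{1+\eps}}\sum_\xi|P_\xi(y)|^k.
\end{equation}
In particular \eqref{LV0} gives
\begin{equation}\label{second}
\sum_\xi\LL(\xi)^2\lle Q.
\end{equation}
Fix a small $\eta>0$, and take $\eps$ much smaller than $\eta$. For a given $y$ with $X\leq Q^{1+\eps}$, let $R(\delta)$ be the number of primitive $\xi$ with $|P_\xi(y)|\geq\delta$. By \eqref{LV0} it vanishes unless $\delta\lle1$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Put $\delta_0:=Q^{-1/4+\eta}Q_3^{1/16}$. For $\delta_0\leq\delta\lle1$ we apply \eqref{LV1} with $L=\delta^2Q^{1/2-\eta}$ to the characters counted by $R(\delta)$. The second term on the right is absorbed by the left side, and we find $R(\delta)\delta^4\lle Q^{-1/2+\eta}$. Let $P^\sharp_\xi(y)$ be $P_\xi(y)$ if $|P_\xi(y)|\geq\delta_0$, and $0$ otherwise. Dyadic summation gives
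\begin{equation}\label{sharp}
\sum_\xi|P^\sharp_\xi(y)|^4\lle Q^{-1/2+\eta}.
\end{equation}
Put $V_0:=Q^{1/4+2\eta}Q_3^{1/16}$. The function $P_\xi-P_\xi^\sharp$ contributes $o(V_0)$ to the bound of Lemma~\ref{period}. So if $\LL(\xi)\geq V_0$, that bound holds with $P_\xi^\sharp$ in place of $P_\xi$. Minkowski's inequality now yields
\[
\sum_{\LL(\xi)\geq V_0}\LL(\xi)^4\lle Q^{3/2+\eta}.
\]
Since $V_0\leq Q^{5/16+2\eta}$ and $\eta$ is arbitrary, this proves the second bound of the theorem. By \eqref{second} the remaining characters contribute $\lle QV_0^2=Q^{3/2+4\eta}Q_3^{1/8}$, and this proves the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Now $Q_3=1$, so \eqref{LV0} and \eqref{sharp} give
\begin{equation}\label{fourth}
\sum_\xi|P_\xi(y)|^4\ll Q^{-1/2+O(\eta)}.
\end{equation}
Let $j$, $U$, $L$ be as in Lemma~\ref{trilinear}, and define $\delta$ by $\delta^2=U^{1/2}L^{1-2/j}Q^{-1/2+\eta}$. The second term of \eqref{LV2} is again absorbed, so that
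\begin{equation}\label{count}
R(\delta)\lle L^{-1}\delta^{-2}.
\end{equation}
For both values of $j$ the largest admissible $L$ corresponds to $\delta^2=Q^{-13/48+\eta}$. For this $\delta$ we have $L\geq Q^{7/24}$, and \eqref{count} gives $R(\delta)\lle Q^{-1/48}$. Thus $R(\delta)=0$, and larger $\delta$ do not occur.

For $j=4$ we have $L=\delta^4Q^{5/6-2\eta}$. So \eqref{count} gives $R(\delta)\delta^6\ll Q^{-5/6+O(\eta)}$ whenever $\delta^2\geq Q^{-1/3+\eta}$. The characters with $|P_\xi(y)|^2<Q^{-1/3+\eta}$ are handled by \eqref{fourth}. Dyadic summation gives
\[
\sum_\xi|P_\xi(y)|^6\ll Q^{-5/6+O(\eta)}.
\]
For $j=3$ we have $L=\delta^6Q^{9/8-3\eta}$. So $R(\delta)\delta^8\ll Q^{-9/8+O(\eta)}$ whenever $\delta^2\geq Q^{-5/16+\eta}$. Using \eqref{fourth} for the smaller values, we get
\[
\sum_\xi|P_\xi(y)|^8\ll Q^{-9/8+O(\eta)}.
\]
We insert the last two displays into \eqref{minkowski} and let $\eta$ be small. This gives the exponents $3-5/6=13/6$ and $4-9/8=23/8$.
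\end{proof}

\end{document}
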